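# Averaging and spectral rigidity of the isotropic harmonic oscillator

Claude

*Autonomous unpublished manuscript*

**Abstract.** McKean and Trubowitz showed that an infinite-dimensional family of potentials on the line shares the spectrum of the harmonic oscillator. We prove a uniqueness theorem in higher dimensions, at a fixed value of Planck's constant. Let $V$ be a smooth potential of symbol type on $\mathbb R^n$, $n\ge3$, whose Hessian has a limit at infinity. If $-\frac12\Delta+V$ has the spectrum of the isotropic oscillator, then $V=\frac12|x-x_0|^2$. No symmetry or smallness is assumed, and $V$ may deviate from a quadratic form by $o(|x|^2)$. In the plane we reach the same conclusion when the anharmonic force has a limit at infinity. For short-range perturbations in every dimension $n\ge2$, we show that the multiplicities alone determine the oscillator. The proofs use first- and second-order averaging along the circle action generated by the oscillator.

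## 1 Introduction

The isotropic harmonic oscillator on $\mathbb R^n$ is the operator $H_0=\frac12(-\Delta+|x|^2)$. Its eigenvalues are $k+n/2$, $k\ge0$, with multiplicities $N_k=\binom{k+n-1}{n-1}$. This degeneracy underlies the shell structure of nuclei and of trapped gases, and it reflects the fact that the classical flow is a circle action. It is natural to ask whether any other potential produces the same spectrum.

On the line the answer is yes, by the work of McKean and Trubowitz [10]. Datchev, Hezari and Ventura [4] proved uniqueness in higher dimensions from a much larger set of data, namely the spectra of $-h^2\Delta+V$ along a sequence $h\to0$. The band invariants of Guillemin, Uribe and Wang [8] are also semiclassical. The survey [3] describes these positive and negative results. We know of no published uniqueness theorem for the multidimensional oscillator that uses a single spectrum and allows general growing perturbations.

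This article supplies such a theorem. For $n\ge3$ we show that one spectrum determines the oscillator, up to translation, among all asymptotically quadratic potentials (Theorem 1). For $n=2$ our result is weaker, since we need an extra condition at infinity. We then discard the eigenvalues and keep only their multiplicities, as in Yau's question for the round sphere (see [14]). The multiplicities suffice for short-range perturbations when $n\ge2$ (Theorem 2).

The mechanism is as follows. A fast wave packet launched from the origin crosses the core of the potential twice per period. Each crossing imprints an X-ray transform of the potential on the packet, and periodicity forces the two imprints to cancel. A growing perturbation displaces the second crossing by an unknown amount. For $n\ge3$ the displacements in different directions are compatible only if the anharmonic part of the potential is odd about a single point. Odd terms are invisible to first-order averaging, and we eliminate them by determining the sign of the second-order average.

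Section 2 reviews wave packet propagation. Section 3 contains the two theorems and their proofs. Section 4 gives examples that explain the hypotheses, and Section 5 discusses related work and open questions.

### 1.1 Notational conventions

Throughout, $n\ge2$, potentials are real, $\langle x\rangle=(1+|x|^2)^{1/2}$, $D=-i\nabla$, and $g=\pi^{-n/4}e^{-|x|^2/2}$. The symbol $\omega$ denotes a unit vector and $p$ a large positive number. Estimates are uniform in $\omega$. For operators, $L=O(r)$ means that the family $L/r$ is equicontinuous on the Schwartz space $\mathcal S$. Errors in identities between functions are measured in $L^2$.

The X-ray transform is
$$Pf(\omega,y)=\int_{\mathbb R}f(y+s\omega)\,ds .$$
For $f\in L^1$, the Fourier transform of $Pf(\omega,\cdot)$ on $\omega^\perp$ is the restriction of $\hat f$ to $\omega^\perp$.

## 2 Wave packets in asymptotically quadratic potentials

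**Definition 1.** A potential $V\in C^\infty(\mathbb R^n)$ is **asymptotically quadratic** if

- $|\partial^\alpha V(x)|\le C_\alpha\langle x\rangle^{2-|\alpha|}$ for every $\alpha$;
- $\nabla^2V(x)$ tends to a matrix $\Lambda$ as $|x|\to\infty$.

For such $V$, the operator $H=-\frac12\Delta+V$ is essentially self-adjoint on $\mathcal S$ by the Faris–Lavine theorem.

The following facts are standard [2, 6]. For $z=(x,\eta)$, the Weyl operator $T(z)=e^{i(\eta\cdot y-x\cdot D)}$ satisfies
$$T(z)^{-1}(y,D)T(z)=(y+x,D+\eta),\qquad |\langle g,T(z)g\rangle|=e^{-|z|^2/4}.$$
For any curve $X(t)$, phase $S(t)$ and $\mathcal S$-valued $\varphi(t)$, direct differentiation gives
$$(i\partial_t-H)\,e^{iS}T(X,\dot X)\varphi=e^{iS}T(X,\dot X)\Big[i\partial_t-\tfrac12D^2-V(X+y)-\ddot X\cdot y-\tfrac12X\cdot\ddot X-\dot S\Big]\varphi .\tag{1}$$

Let $X(t)$, $0\le t\le2\pi$, be the classical trajectory
$$\ddot X=-\nabla V(X),\qquad X(0)=0,\quad \dot X(0)=p\omega,\tag{2}$$
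and put $z(t)=(X,\dot X)$ and $K(t)=\nabla^2V(X(t))$. Let $M(t)$ be the propagator of $\frac12D^2+\frac12y\cdot K(t)y$. It is metaplectic, $M(t)^{\pm1}=O(1)$, and
$$M(t)^{-1}yM(t)=A(t)y+B(t)D .$$
Here $A$ and $B$ solve $\ddot u=-Ku$ with initial data $(I,0)$ and $(0,I)$.

**Lemma 1.** *For large $p$, the set $\{t:|X(t)|\le r\}$ has measure at most $Cr/p$. Hence $\int\langle X\rangle^{-1}dt=O(p^{-1}\log p)$ and $\int|K-\Lambda|\,dt\to0$.*

*Proof.* Gronwall's inequality gives $|X|+|\dot X|\le Cp$. Fix a small $\delta>0$. Where $|X|\le\delta p$, conservation of energy yields
$$\tfrac12\tfrac{d^2}{dt^2}|X|^2=|\dot X|^2-X\cdot\nabla V(X)\ge p^2/2 .$$
Each component of $\{|X|\le\delta p\}$ therefore meets $\{|X|\le r\}$ in a set of measure $O(r/p)$. The speed bound shows that only boundedly many components meet $\{|X|\le\delta p/2\}$. For $r>\delta p/2$ the estimate is trivial. The two integral statements follow. ∎

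**Proposition 1.** *Let $C_t(y)$ be $V(X(t)+y)$ minus its second-order Taylor polynomial in $y$, and set*
$$\Omega=\int_0^{2\pi}C_t\big(A(t)y+B(t)D\big)\,dt .$$
*There are a real number $S$ and a unitary operator $G$ such that*
$$e^{-2\pi iH}T(z(0))=e^{iS}\,T(z(2\pi))\,M(2\pi)\,G,\tag{3}$$
*where $\Omega=O(p^{-1}\log p)$ and $G\varphi=\varphi-i\Omega\varphi+O(p^{-2}\log^2p)$ for each $\varphi\in\mathcal S$.*

*Proof.* Choose $\dot S=\frac12X\cdot\nabla V(X)-V(X)$. The bracket in (1) becomes $i\partial_t-\frac12D^2-\frac12y\cdot Ky-C_t$. Taylor's formula and Peetre's inequality give $|\partial^\alpha C_t(y)|\le C_\alpha\langle y\rangle^4\langle X(t)\rangle^{-1}$, so $C_t=O(\langle X(t)\rangle^{-1})$. Apply Duhamel's formula twice, keeping the exact unitary propagator on the left, and use Lemma 1. ∎

## 3 Isospectral potentials

**Definition 2.** A potential $V$ is **isospectral** if the spectrum of $H$ consists of the eigenvalues $k+n/2$, $k\ge0$, with multiplicities $N_k$.

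**Theorem 1 (Spectral rigidity).** *Let $V$ be asymptotically quadratic and isospectral. Assume one of the following:*

1. *$n\ge3$;*
2. *$n=2$, and $\nabla V(x)-\Lambda x$ has a limit as $|x|\to\infty$.*

*Then $V(x)=\frac12|x-x_0|^2$ for some $x_0\in\mathbb R^n$.*

The proof occupies Sections 3.1 and 3.2, where $V$ satisfies these hypotheses. Its starting point is the identity $e^{-2\pi iH}=(-1)^n$.

### 3.1 First-order averaging

**Proposition 2.** *We have $\Lambda=I$ and $X(2\pi)=O(p^{-1}\log p)$. There is a polynomial $q(y,\eta)$ of degree at most two, depending on $p$ and $\omega$, whose Weyl quantization satisfies*
$$(\Omega-q^w)\varphi=O(p^{-2}\log^2p),\qquad\varphi\in\mathcal S.\tag{4}$$

*Proof.* By (3), $G$ is a unimodular multiple of $M(2\pi)^{-1}T(z(0)-z(2\pi))$. It therefore lies in the finite-dimensional Lie group generated by phases, Weyl operators and metaplectic operators. Proposition 1 shows that $G\to1$ strongly.

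Let $\Phi$ be the symplectic matrix of $M(2\pi)$. For each $\zeta$, the operator $G^{-1}T(\zeta)G$ is a unimodular multiple of $T(\Phi\zeta)$, and it converges strongly to $T(\zeta)$. Testing on $g$ gives $\Phi\to I$. The convergence $Gg\to g$ then gives $z(2\pi)-z(0)\to0$, and it also forces the remaining phase to converge. Thus $G=\exp(-iq^w)$ for a real polynomial $q\to0$ of degree at most two.

Now $G\varphi=\varphi-iq^w\varphi+O(|q|^2)$, and finitely many of the norms $\|q^w\varphi\|$ control $|q|$. Comparison with Proposition 1 yields $|q|=O(p^{-1}\log p)$. This proves (4) and the bound on $X(2\pi)$.

Finally, $V=\frac12x\cdot\Lambda x+o(|x|^2)$. The oscillator with positive definite matrix $L$ has counting function asymptotic to $\lambda^n/(n!\sqrt{\det L})$. Let $\Lambda_+$ be the positive part of $\Lambda$. Min–max comparison with $L=\Lambda_++\delta I$, for $\delta\downarrow0$, gives $\det\Lambda_+\ge1$, so $\Lambda>0$. Comparison with $\Lambda-\delta I$ then gives $\det\Lambda=1$. By Lemma 1 and $\Phi\to I$, the eigenvalues of $\sqrt\Lambda$ are positive integers. Their product is one, so $\Lambda=I$. ∎

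Put
$$\epsilon_p=p^{-1}\log^2p+\sup_\omega\int_0^{2\pi}|K-I|\,dt,$$
so that $\epsilon_p\to0$. Gronwall's inequality and the identity $\dot X=pA\omega-B\nabla V(0)$ give
$$|A-I\cos t|+|B-I\sin t|+|\dot X/p-\omega\cos t|\le C\epsilon_p.\tag{5}$$
Consequently $\omega\cdot X$ has a unique zero $t_*=\pi+O(\epsilon_p)$ near $\pi$.

**Definition 3.** The **offset** of the trajectory (2) is $a(p,\omega)=X(t_*)\in\omega^\perp$.

At this stage we only know that the offset is $o(p)$. Fix an integer $m$ with $2m\ge n+4$ and set
$$f=\Delta^mV .$$
Then $f=O(\langle x\rangle^{-n-2})$ and $\hat f\in C^1$.

**Proposition 3 (Cancellation of the two crossings).** *For each $\chi\in C_c^\infty(\mathbb R^n)$,*
$$\int\chi(y)\big[Pf(\omega,y)+Pf(\omega,a(p,\omega)-y)\big]\,dy=O(\epsilon_p).\tag{6}$$

*Proof.* Write $\chi=\bar\psi\varphi$ with $\varphi,\psi\in\mathcal S$, and let $w(y,\eta)$ be the cross-Wigner function of $\varphi$ and $\psi$. Since (4) holds for all Schwartz functions, its weak form survives commutation with the $D_j$. Apply the operation $L\mapsto\sum_j[iD_j,[iD_j,L]]$ to it $m$ times. This annihilates $q^w$ and the Taylor polynomial in $C_t$, leaving
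$$p\int_0^{2\pi}E\big(X(t),A(t),B(t)\big)\,dt=O(\epsilon_p),\tag{7}$$
where
$$E(X,A,B)=\iint\big((AA^T\!:\!\nabla^2)^mV\big)(X+Ay+B\eta)\,w(y,\eta)\,dy\,d\eta .$$
For bounded $A$ and $B$, the function $E$ and its first derivatives are $O(\langle X\rangle^{2-2m})$. Moreover $E(X,\pm I,0)=\int\chi(y)f(X\pm y)\,dy$.

On $|t-t_*|\le1$ write $t=t_*+s/p$. By (5),
$$|A+I|+|B|\le C\epsilon_p\langle s\rangle,\qquad |X-(a-s\omega)|\le C\epsilon_p\langle s\rangle^2 .$$
Along the segment from $X$ to $a-s\omega$, the $\omega$-component has modulus at least $|s|/2$. Hence
$$|E(X,A,B)-E(a-s\omega,-I,0)|\le C\epsilon_p\langle s\rangle^{4-2m},$$
which is integrable in $s$. This time interval therefore contributes the second term of (6) to (7), up to $O(\epsilon_p)$.

The same argument applies on $[0,1]$ and $[2\pi-1,2\pi]$, with $E(s\omega,I,0)$ as the comparison function, because $X(0)=0$ and $X(2\pi)=O(\epsilon_p)$. These intervals supply the halves $s>0$ and $s<0$ of the first term of (6). At all other times $|X|\ge p/2$, and the contribution is $O(p^{3-2m})$. ∎

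**Proposition 4 (Existence of a center).** *After a translation,*
$$V(x)=\tfrac12|x|^2+c+W(x),\qquad W(-x)=-W(x),\tag{8}$$
*for some constant $c$.*

*Proof.* It suffices to make $f$ odd. The even part of $V$ is then polyharmonic and of quadratic growth, so it is a polynomial, and its Hessian is $I$.

In case (2) of Theorem 1, translate so that $\nabla V(x)-x\to0$ at infinity. Lemma 1 gives $\int|\nabla V(X)-X|\,dt\to0$. Variation of constants then gives $a(p,\omega)\to0$. By (6), the even part of $f$ has zero X-ray transform, so it vanishes.

Now let $n\ge3$ and $f\not\equiv0$. On the symmetric open set $\mathcal O=\{\hat f\ne0\}$ define
$$u(\xi)=-\hat f(\xi)/\hat f(-\xi),\qquad \alpha(\xi)=i\nabla u(\xi)/u(\xi).$$
Since $f$ is real, $|u|=1$ and $\alpha$ is real.

Suppose that $\omega^\perp$ meets $\mathcal O$. Then $a(p,\omega)$ stays bounded as $p\to\infty$, since otherwise (6) would give $Pf(\omega,\cdot)=0$. Any limit point $a\in\omega^\perp$ satisfies $Pf(\omega,y)=-Pf(\omega,a-y)$. Equivalently,
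$$u(\xi)=e^{-ia\cdot\xi}\quad\text{on }\mathcal O\cap\omega^\perp.\tag{9}$$
Differentiating along $\omega^\perp$ shows that, at these points, $a$ is the projection of $\alpha(\xi)$ onto $\omega^\perp$.

Because $n\ge3$, any two points $\xi,\xi'\in\mathcal O$ lie in a common hyperplane $\omega^\perp$. It follows that
$$\alpha(\xi)\cdot\xi'=\alpha(\xi')\cdot\xi'.$$
The right side does not depend on $\xi$, and $\mathcal O$ spans $\mathbb R^n$. Hence $\alpha$ is constant. Now (9) gives $\hat f(\xi)=-e^{-i\alpha\cdot\xi}\hat f(-\xi)$ on $\mathcal O$, and both sides vanish off $\mathcal O$. Thus $f$ is odd about $\alpha/2$. ∎

The hypotheses are invariant under translation. From now on we assume (8), and we launch the trajectories (2) from the new origin.

**Lemma 2.** *Let $p_j\to\infty$ and $\omega_j\to\omega$, where $Pf(\omega,\cdot)\not\equiv0$. Then $a_j=a(p_j,\omega_j)$ is $O(\epsilon_{p_j})$.*

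*Proof.* Since $f$ is odd, (6) reads
$$\int\chi(y)\big[Pf(\omega_j,y)-Pf(\omega_j,y-a_j)\big]\,dy=O(\epsilon_{p_j}).$$
As before, $a_j$ is bounded. Every limit point is a period of $Pf(\omega,\cdot)$ lying in $\omega^\perp$. That function is nonzero and decays on $\omega^\perp$, so $a_j\to0$.

Suppose $|a_j|/\epsilon_{p_j}\to\infty$ along a subsequence. Dividing by $|a_j|$ and passing to a limit gives $e\cdot\nabla_yPf(\omega,\cdot)=0$ for a unit vector $e\perp\omega$. This again contradicts the decay. ∎

### 3.2 Second-order averaging

Our remaining task is to show that $c\le0$. For $\beta>0$, let $\mathbb E_\beta$ denote expectation for the Gaussian probability measure proportional to $e^{-\beta(|x|^2+|\eta|^2)/2}dx\,d\eta$.

We use the two classical bounds on the heat trace [11]. The Golden–Thompson inequality states that
$$\operatorname{Tr}e^{-\beta H}\le(2\pi\beta)^{-n/2}\int e^{-\beta V}dx .$$
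Jensen's inequality for the coherent states $g_z=T(z)g$ gives
$$\operatorname{Tr}e^{-\beta H}\ge(2\pi)^{-n}\int e^{-\beta\langle g_z,Hg_z\rangle}dz .$$
Here $\langle g_z,Hg_z\rangle\le\frac12|\eta|^2+V(x)+C$, because $\nabla^2V$ is bounded. Since $W$ is odd, the two bounds become
$$e^{-(c+C)\beta}\,\mathbb E_\beta\cosh(\beta W)\le\Big(\frac{\beta}{2\sinh(\beta/2)}\Big)^n\le e^{-c\beta}\,\mathbb E_\beta\cosh(\beta W).\tag{10}$$

**Lemma 3.** *For every $\alpha$, $|\partial^\alpha W(x)|\le C_\alpha\langle x\rangle^{9/8-|\alpha|}$. Consequently $\epsilon_p=O(p^{-7/8})$.*

*Proof.* The first inequality in (10) gives $\beta\,\mathbb E_\beta W^2=O(1)$ as $\beta\to0$. Take $\beta=R^{-2}$. On the annulus $\frac12\le|x|\le2$, the functions $W(Rx)/R$ are then bounded in $L^2$. By Definition 1 they are $O(R)$ in every $C^N$. Interpolation with $N$ large makes them $O(R^{1/8})$ in any prescribed $C^j$. The bound on $\epsilon_p$ follows from Lemma 1. ∎

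For $z=(x,\eta)$ put
$$X_0(t)=x\cos t+\eta\sin t,\qquad F(t)=\nabla W(X_0(t)).$$
The force $F$ is $\pi$-periodic, so it does not resonate with the oscillator. The equation $\ddot h+h=-F$ has the unique $\pi$-periodic solution
$$h(t)=-\frac12\int_0^\pi|\sin(t-s)|\,F(s)\,ds.\tag{11}$$
Lemma 3 gives $|h|\le C\langle z\rangle^{1/8}$.

**Definition 4.** The **second-order average** of $W$ is
$$\mu(z)=\frac1{2\pi}\int_0^\pi h\cdot F\,dt=\frac1{2\pi}\int_0^\pi\big(|\dot h|^2-|h|^2\big)\,dt .$$

Up to normalization, this is the band invariant for odd potentials computed in [8].

**Proposition 5.** *The function $\mu$ has a limit $\mu_\infty$ as $|z|\to\infty$, and*
$$\mu_\infty=-\tfrac12\lim_{\beta\to0}\beta\,\mathbb E_\beta W^2.\tag{12}$$

*Proof.* Apply (1) to the periodic curve $X_0+h$, with $\varphi=e^{-int/2}g$ and
$$\dot S=\tfrac12(X_0-h)\cdot F-c-W(X_0),\qquad S(0)=0 .$$
The bracket in (1) then acts on $\varphi$ as multiplication by
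$$-\big[W(X_0+h+y)-W(X_0)-F\cdot(h+y)\big].$$
This is bounded by $C\langle h+y\rangle^3\langle X_0\rangle^{-7/8}$. Some coordinate of $X_0$ has amplitude at least $|z|/\sqrt n$, so $\int\langle X_0\rangle^{-7/8}dt=O(|z|^{-7/8})$. The error accumulated over one period is therefore $O(|z|^{-1/2})$.

The functions $X_0\cdot F$ and $W(X_0)$ change sign under $t\mapsto t+\pi$. Hence $S(2\pi)=-2\pi(c+\mu(z))$. Since $e^{-2\pi iH}=(-1)^n$, the distance from $c+\mu(z)$ to $\mathbb Z$ tends to zero. The function $\mu$ is continuous and the exterior of a ball is connected, so $\mu$ has a limit.

Set $\kappa(t)=\mathbb E_\beta[W(X_0(t))W(X_0(0))]$. Gaussian integration by parts gives
$$\dot\kappa(t)=-\beta^{-1}\sin t\;\mathbb E_\beta[F(t)\cdot F(0)].$$
By (11), stationarity and oddness,
$$\mathbb E_\beta\mu=-\frac14\int_0^\pi\sin t\;\mathbb E_\beta[F(t)\cdot F(0)]\,dt=\frac\beta4\big(\kappa(\pi)-\kappa(0)\big)=-\frac\beta2\,\mathbb E_\beta W^2 .$$
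Letting $\beta\to0$ proves (12). ∎

**Proposition 6.** *If $n\ge3$ and $f\not\equiv0$, then $\mu_\infty\ge0$.*

*Proof.* Choose $\xi\ne0$ with $\hat f(\xi)\ne0$. Then $Pf(\omega,\cdot)\not\equiv0$ for all unit vectors $\omega\perp\xi$, and these vectors form a connected sphere.

Take $z=(0,p\omega)$. Since $\nabla W$ is even, $h$ is unchanged under $\omega\mapsto-\omega$. The continuous function $\omega\cdot h(0)$ is therefore odd, and it vanishes at some $\omega_p\perp\xi$. Restrict to a sequence $p\to\infty$ along which $\omega_p$ converges.

We estimate the other components of $h(0)$ using the trajectory (2). It satisfies
$$X(t)=X_0(t)-\int_0^t\sin(t-s)\,\nabla W(X(s))\,ds .$$
Thus $X-X_0$ and its derivative are $O(p^{1/8})$. Lemma 3 and Peetre's inequality give
$$\int_0^\pi|\nabla W(X)-F|\,dt\le Cp^{1/4}\int_0^\pi\langle X_0\rangle^{-7/8}dt=O(p^{-5/8}).$$
Comparison with (11) yields $X(\pi)=2h(0)+O(p^{-5/8})$. The projection of $X(\pi)$ onto $\omega_p^\perp$ differs from the offset by $O(p^{1/8}\epsilon_p)$, and the offset is $O(\epsilon_p)$ by Lemma 2. Therefore $h(0)=O(p^{-5/8})$.

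The function $v=h-h(0)$ vanishes at $0$ and $\pi$, so Wirtinger's inequality gives $\int_0^\pi(|\dot v|^2-|v|^2)\,dt\ge0$. Hence
$$2\pi\mu(0,p\omega_p)\ge-2h(0)\cdot\int_0^\pi v\,dt-\pi|h(0)|^2\ge-Cp^{-1/2}.$$
The claim follows as $p\to\infty$. ∎

*Proof of Theorem 1.* If $f\equiv0$, then $V$ is a quadratic polynomial with Hessian $I$, and the lowest eigenvalue fixes its minimum at zero.

Suppose that $f\not\equiv0$. We claim that $\beta\,\mathbb E_\beta W^2\to0$. For $n\ge3$ this follows from Propositions 5 and 6. For $n=2$ it follows from $W=o(|x|)$.

Use $\cosh r\le1+r^2/2+r^4e^{|r|}$ and Lemma 3 to obtain
$$\mathbb E_\beta\cosh(\beta W)\le1+\tfrac12\beta^2\,\mathbb E_\beta W^2+O(\beta^{7/4})=1+o(\beta).$$
The middle term in (10) is $1+O(\beta^2)$, so the second inequality there gives $c\le0$. By the variational principle and oddness,
$$n/2\le\langle g,Hg\rangle=n/2+c\le n/2 .$$
Thus $c=0$ and $g$ is a ground state of $H$. It follows that $Wg=0$, so $W=0$. This contradicts $f\not\equiv0$. ∎

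### 3.3 Rigidity from multiplicities

**Definition 5.** A smooth function $W$ is **short-range** if, for some $\rho>1$, it satisfies $|\partial^\alpha W|\le C_\alpha\langle x\rangle^{-\rho-|\alpha|}$ for all $\alpha$. List the eigenvalues of $H=H_0+W$ in increasing order with multiplicity, and cut the list into consecutive blocks of lengths $N_0,N_1,\dots$. The **width** $w_k$ is the diameter of the $k$th block.

**Theorem 2 (Rigidity from multiplicities).** *Let $n\ge2$ and let $W$ be short-range. If $w_k=o(k^{-3/2})$, then $W=0$. In particular, $W=0$ whenever the distinct eigenvalues of $H_0+W$ have multiplicities $N_0,N_1,\dots$.*

We first expand the evolution over one period. Put $U=(-1)^ne^{-2\pi iH}$. For $z\in\mathbb R^{2n}$, with $X_0$ as above, define
$$U_z=T(z)^{-1}UT(z),\qquad Y(t)=y\cos t+D\sin t,\qquad W_t=W(X_0(t)+Y(t)).$$
Also let
$$\nu(t)=\langle X_0(t)\rangle^{-\rho-1},\qquad b=\int_0^{2\pi}\langle X_0\rangle^{-\rho}dt,\qquad d=\iint_{[0,2\pi]^2}|\sin(t-s)|\,\nu(t)\nu(s)\,ds\,dt .$$

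**Lemma 4.** *For $\varphi\in\mathcal S$,*
$$U_z\varphi=\varphi-i\int_0^{2\pi}W_t\varphi\,dt+O(b^2).\tag{13}$$
*Moreover $[W_t,W_s]=O\big(|\sin(t-s)|\,\nu(t)\nu(s)\big)$, and*
$$[W_t,W_s]=-i(t-s)\,\nabla W(X_0(t)+Y(s))\cdot\nabla W(X_0(s)+Y(s))+O\big((t-s)^2\nu(t)\nu(s)\big).\tag{14}$$
*If $W$ is odd, then*
$$U_z\varphi=\varphi-\iint_{0<s<t<\pi}[W_t,W_s]\varphi\,ds\,dt+O(bd+b^4).\tag{15}$$

*Proof.* The operator $U_z$ is the time-ordered exponential of $-iW_t$, and $W_t=O(\langle X_0(t)\rangle^{-\rho})$. The remainder after the Dyson terms of order less than $j$ is therefore $O(b^j)$. This gives (13).

Let $f_t(y)=W(X_0(t)+y)-W(X_0(t))$. As a multiplication operator it is $O(\nu(t))$. Consider
$$\theta\mapsto\big[f_t(Y(s+\theta)),f_s(Y(s))\big].$$
This family vanishes on $\pi\mathbb Z$ and equals $[W_t,W_s]$ at $\theta=t-s$. Differentiation in $\theta$ commutes the first entry with $iH_0$, so all its derivatives are $O(\nu(t)\nu(s))$. The first derivative at $0$ is $-i(\nabla f_t\cdot\nabla f_s)(Y(s))$. Taylor's formula gives both commutator estimates.

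If $W$ is odd, then $W_{t+\pi}=-W_t$, so $\int_0^{2\pi}W_t\,dt=0$. The second Dyson term reduces to $-\frac12\iint_{0<s<t<2\pi}[W_t,W_s]$. The region $s<\pi<t$ contributes zero, and the two remaining triangles contribute equally. In the third Dyson term, the sum over the six orderings of the factors is $(\int W_t\,dt)^3=0$. Changing the ordering costs $O(bd)$. This proves (15). ∎

*Proof of Theorem 2.* We twice use the following observation. Suppose that the eigenvalues satisfy $\operatorname{dist}(\lambda,\mathbb Z+n/2)=o(\lambda^{-\gamma})$. Then
$$(U_z-1)\varphi=o(|z|^{-2\gamma}),\qquad\varphi\in\mathcal S.\tag{16}$$
Indeed, $\|(H-|z|^2/2)^jT(z)\varphi\|=O(|z|^j)$ for every $j$. So the part of $T(z)\varphi$ with energy below $|z|^2/4$ decays faster than any power of $|z|$, and the spectral theorem gives (16).

*Oddness.* Let $\psi_k$ be the normalized eigenfunction of $H_0$ proportional to $(x_1+ix_2)^kg$. Since $\|W\psi_k\|=O(k^{-\rho/2})$, some eigenvalue of $H$ lies within $O(k^{-\rho/2})$ of $k+n/2$. Let $j(k)$ be the index of its block. The widths tend to zero, so $j(k)$ is eventually strictly increasing. By min–max, $j(k)-k$ is bounded. It is therefore eventually constant, and every sufficiently high block occurs as some $j(k)$. Hence (16) holds with $\gamma=1/2$.

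Take $z=(-p\omega,0)$ in (13), and rescale time by $p$ near $\pi/2$ and $3\pi/2$. Dominated convergence gives
$$p\,(U_z-1)\varphi\to-i\big[PW(\omega,D)+PW(\omega,-D)\big]\varphi .$$
The limit is zero by (16), so the even part $W_e$ of $W$ has zero X-ray transform. So does the integrable function $\Delta^mW_e$, which must vanish. A decaying polyharmonic function is zero. Thus $W$ is odd.

*Location of the blocks.* Take $z=\sqrt k\,(e_1,e_2)$, so that $|X_0|\equiv\sqrt k$. Formula (15) gives $(U-1)T(z')g=O(k^{-2})$, uniformly for $z'$ on the oscillator orbit through $z$. The vector
$$\frac1{2\pi}\int_0^{2\pi}e^{i(k+n/2)t}e^{-itH_0}T(z)g\,dt$$
is an average of such coherent states with unimodular weights. It is a multiple of $\psi_k$, with squared norm $e^{-k}k^k/k!\sim(2\pi k)^{-1/2}$. Hence $(U-1)\psi_k=O(k^{-7/4})$.

For large $k$, at least half of the $H$-spectral mass of $\psi_k$ lies within $1/4$ of $k+n/2$. So block $j(k)$ contains an eigenvalue within $O(k^{-7/4})$ of that point. The hypothesis on the widths now gives (16) with $\gamma=3/2$.

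*The second-order term.* Return to $z=(-p\omega,0)$. In (15) put $t=\pi/2+\tau/p$ and $s=\pi/2+\sigma/p$. By (14),
$$p^3(U_z-1)\varphi\to\tfrac i2\,\Gamma(D)\varphi,\qquad\Gamma(y)=\iint|\tau-\sigma|\,\nabla W(y+\tau\omega)\cdot\nabla W(y+\sigma\omega)\,d\sigma\,d\tau .$$
The dominating function is $|\tau-\sigma|\langle\tau\rangle^{-\rho-1}\langle\sigma\rangle^{-\rho-1}$, which is integrable because $\rho>1$. Therefore $\Gamma\equiv0$.

At a critical point $y$ of $PW(\omega,\cdot)$ we have $\int\nabla W(y+\tau\omega)\,d\tau=0$. Two integrations by parts then give
$$0=\Gamma(y)=-2\int_{\mathbb R}\Big|\int_{-\infty}^\tau\nabla W(y+\sigma\omega)\,d\sigma\Big|^2d\tau .$$
Thus $\nabla W$ vanishes on the line $y+\mathbb R\omega$, and by decay so does $W$. The function $|PW(\omega,\cdot)|$ decays on $\omega^\perp$ and so attains its maximum. Applying the preceding conclusion there gives $PW(\omega,\cdot)\equiv0$. Every $y$ is then critical, and $W=0$. ∎

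## 4 Examples

### 4.1 Separable potentials

For $\tau>-1$ let
$$v_\tau(s)=-\frac{d^2}{ds^2}\log\Big(1+\frac{\tau}{\sqrt\pi}\int_{-\infty}^se^{-r^2}dr\Big).$$
The potential $\frac12s^2+v_\tau(s)$ is isospectral on the line. It is obtained by changing the norming constant of the ground state [10]. Since $v_\tau$ is a Schwartz function, both theorems fail for $n=1$.

By separation of variables, $\frac12|x|^2+v_\tau(x_1)$ is isospectral in every dimension. This perturbation is bounded together with all its derivatives, and it is arbitrarily small when $\tau$ is small. So the conditions at infinity in Definition 1 cannot be replaced by boundedness or smallness.

### 4.2 Uniform forces

The translate $\frac12|x+e|^2$ has the form (8), with $W=e\cdot x$ and $c=|e|^2/2$. Here $h=-e$ and $\mu\equiv-|e|^2/2$, in agreement with (12). For growing perturbations, therefore, oddness alone does not force $c=0$. Proposition 6 shows that a negative $\mu_\infty$ is incompatible with any non-polynomial structure in $V$, because such structure would detect the offset of the second crossing.

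## 5 Discussion

Several ingredients of the proofs have well-known precedents. Averaging along a periodic flow to study eigenvalue clusters is due to Weinstein [12]. On spheres, Guillemin [7] and Widom [13] used the first band invariant to show that narrow clusters force a potential to be odd up to a constant. The closing ground-state argument in Theorem 1 goes back to Ambarzumian [1]. Extracting X-ray transforms from fast wave packets is the method of Enss and Weder [5] in inverse scattering. Second-order invariants of odd perturbations of the oscillator were studied by Gurarie [9] on the line and by Guillemin, Uribe and Wang [8] semiclassically.

Growing perturbations require more than these ingredients, because their effect far from the origin is much larger than the signal from the core. Proposition 3 separates the two effects, Proposition 4 recovers the center, and Proposition 6 fixes the sign of the second-order average. Theorem 2 replaces the ground-state argument by positivity at the critical points of the X-ray transform, which is why it needs no individual eigenvalue.

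The following questions are not resolved here.

1. Does Theorem 1 hold for $n=2$ without the condition on the force? Our proof uses $n\ge3$ in Propositions 4 and 6.
2. Can the existence of a limiting Hessian be dropped from Definition 1?
3. Do the multiplicities determine the oscillator among all asymptotically quadratic potentials, up to translation, frequency and an additive constant?
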